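\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\def\Abb{\mathbb{A}} \def\Cbb{\mathbb{C}} \def\Kbb{\mathbb{K}}
\def\Pbb{\mathbb{P}} \def\Qbb{\mathbb{Q}} \def\Zbb{\mathbb{Z}}
\def\Ecal{\mathcal{E}} \def\Ocal{\mathcal{O}} \def\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\ddc}{dd^c}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Uniform dynamical Manin--Mumford]{A uniform dynamical Manin--Mumford theorem for automorphisms of H\'enon type}
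\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of periodic points of a plane polynomial automorphism of H\'enon type on an irreducible algebraic curve in terms of the two degrees alone, unless the curve is the fixed locus of an involution reversing an iterate of the map. The bound is polynomial in the degree of the curve. This makes a theorem of Gauthier and Zhang uniform, and proves the uniformity conjecture of Dujardin and Favre with a constant independent of the Jacobian. Over $\overline{\Qbb}$ we also obtain a uniform height gap.
\end{abstract}
\maketitle

\section{Introduction}

A curve of genus $g\ge2$ meets the torsion subgroup of its Jacobian in a finite set, by Raynaud's theorem~\cite{Ray}. It is now known that the size of this set is bounded in terms of $g$ only; see Dimitrov--Gao--Habegger~\cite{DGH} and K\"uhne~\cite{Kuh}.

In dynamics, where preperiodic points play the role of torsion points, bounds of this kind were obtained by DeMarco--Krieger--Ye~\cite{DKY} for pairs of quadratic polynomials. More recently, Gong--Yap~\cite{GY} treated all pairs of polynomials, Ji--Yap~\cite{JY} split endomorphisms of $(\Pbb^1)^n$, and Gauthier--Taflin~\cite{GT} general regular polynomial endomorphisms, outside an exceptional hypersurface. Abboud--Zhang~\cite{AZ} studied common periodic points in families of plane automorphisms.

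\medskip

Our subject is the set $\Per(f)$ of periodic points of a polynomial automorphism $f$ of $\Cbb^2$ \emph{of H\'enon type}, that is, with $\lim\deg(f^n)^{1/n}>1$. Call an irreducible curve $C\subset\Cbb^2$ \emph{special} if there are a polynomial involution $\sigma$ and an integer $r\ge1$ such that
\[
\Fix(\sigma)=C,\qquad \sigma\circ f^r\circ\sigma=f^{-r}.
\]
Dujardin--Favre showed that special curves carry infinitely many periodic points \cite[Proposition~7.1]{DF}, and made two conjectures about the other curves. The first, that they carry only finitely many, was proved by Gauthier--Zhang~\cite{GZ}, by a method which gives no bound. The second \cite[Conjecture~2]{DF} predicts that, when $|\Jac(f)|\ne1$, the number of these points is bounded in terms of $\deg f$, $\deg C$ and $\Jac(f)$.

We prove a uniform bound with no assumption on the Jacobian.

\begin{mainthm}\label{thm:main}
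There are an absolute constant $c_*\ge2$ and, for each $d\ge2$, a constant $c(d)$ with the following property. Let $f$ be a polynomial automorphism of $\Cbb^2$ of H\'enon type and of degree at most $d$. Let $C\subset\Cbb^2$ be an irreducible curve of degree $D$ which is not special. Then
\[
\#\bigl(C\cap\Per(f)\bigr)\le c(d)\,D^{\,c_*d\log d}.
\]
Moreover $\#(C\cap\Per(f))\le c(f)\,D^{c_*}$, where $c(f)$ depends only on $f$.
\end{mainthm}

A special curve can exist only if $\Jac(f)^{2r}=1$ for some $r\ge 1$. Summing over irreducible components, we get a strong form of the second conjecture.

\begin{maincor}
If in addition $\Jac(f)$ is not a root of unity, every algebraic curve of degree $D$ contains at most $c(d)D^{c_*d\log d}$ periodic points of $f$.
\end{maincor}

Over number fields the same bound holds for points whose canonical height is small compared with the height of $f$; see Theorem~\ref{thm:nbfield}.

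The exponent of $D$ cannot be less than $2$. Indeed, $\Per(f)$ is Zariski dense~\cite{BLS}, so some curve of degree $D$ with smooth projective closure passes through $D(D+3)/2$ periodic points. For $D\ge3$ it is not special, because special curves are isomorphic to $\Abb^1$. We do not know whether a bound $c(d)D^2$ holds; our method does not give it.

\medskip

The proof has three steps. Let $G^\pm$ and $\phi^\pm$ be the Green functions and the B\"ottcher coordinates of $f$. In Section~\ref{sect:zero} we prove a zero estimate: along a branch at infinity of a non-special curve, a suitable ratio $(\phi^-)^A/(\phi^+)^B$ can agree with a constant only up to an order polynomial in $D$. In Section~\ref{sect:green} we work over a number field, and show that many small points force $G^+$ and $G^-$ to be nearly proportional on $C$, in the sense that a certain adelic defect $\kappa$ is small. Finally we bound $\kappa$ from below, by applying the product formula to the first nonzero coefficient provided by the zero estimate. The archimedean places give a bound which is useful when $f$ has small height (Section~\ref{sect:arch}). When $f$ has large height we use the places of bad reduction, where the part of $C$ near the filled Julia set breaks into many small pieces (Section~\ref{sect:bad}).

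Several ideas come from earlier work. The first step is a quantitative version of the passage in \cite{GZ} from a B\"ottcher relation to an involution, through the map $f\times f^{-1}$. An auxiliary polynomial, in the spirit of Xie's algebraization theorem~\cite{Xie}, replaces the use of that theorem, and the comparison of axes in a tree follows Lamy~\cite{Lamy}. The separate treatment of small and large heights goes back to \cite{DKY}, and bad reduction is also the source of uniformity in \cite{GY}, where it is exploited by degeneration. Here we use direct estimates instead of degeneration or equidistribution, and this is what produces polynomial bounds. The main theorem of \cite{GZ} is not assumed.

\subsection*{AI statement} This paper was written by an AI system.

\section{A zero estimate at infinity}\label{sect:zero}

\subsection{Dynamical preliminaries}\label{sect:prelim}
A \emph{normalized H\'enon map} is a composition $f=f_m\circ\cdots\circ f_1$ with
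\[
f_i(x,y)=(y,p_i(y)-\delta_ix),\qquad\delta_i\ne0,
\]
where $p_i$ is monic of degree $d_i\ge2$ and centered (it has no term of degree $d_i-1$). Its degree is $d=d_1\cdots d_m$. Every automorphism of H\'enon type is conjugate to such a map \cite[Theorem~2.6]{FM}. Until the proof of Theorem~\ref{thm:main}, $f$ is normalized and $C$ is an irreducible curve of degree $D$.

\subsubsection{Constants}
The letter $c$ denotes positive constants which depend only on $d$ and may change from line to line. The constants $c_1,c_2,\ldots$ and those implied by $O(\cdot)$ in estimates are absolute. We put
\[
\Delta:=c_0D,
\]
where $c_0\ge d$ is a large integer depending only on $d$. It exceeds the finitely many constants $c$ below, so that these can be absorbed in $\Delta^{O(1)}$.

\subsubsection{Degrees}
Extend $p_i,d_i,\delta_i$ to $m$-periodic sequences, and define polynomials $x_i$, $i\in\Zbb$, by $x_0=x$, $x_1=y$ and
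\begin{equation}\label{eq:rec}
p_i(x_i)=x_{i+1}+\delta_ix_{i-1}.
\end{equation}
Then $x_i\circ f=x_{i+m}$. Define $w_i^\pm>0$, $i\in\Zbb$, by
\[
w_1^+=w_0^-=1,\qquad w^+_{i+1}=d_iw^+_i,\qquad w^-_{i-1}=d_iw^-_i.
\]
The leading form of $x_i$, meaning its homogeneous part of top degree, is $y^{w_i^+}$ for $i\ge1$ and a multiple of $x^{w_i^-}$ for $i\le0$.

\begin{lem}\label{lem:degree}
Let $P\in\Cbb[x,y]$ have degree $L\ge1$. If $d^n>L$, the leading forms of $P\circ f^n$ and $P\circ f^{-n}$ are monomials in $y$ and in $x$ respectively. For all $n\ge0$ we have $\deg(P\circ f^{\pm n})\ge d^{n-1}/L$.
\end{lem}
\begin{proof}
Consider the finite products $\prod x_i^{e_i}$ with $0\le e_i<d_i$. By uniqueness of mixed radix expansions, each monomial in $x,y$ is proportional to the leading form of exactly one of them. So $P$ is a linear combination of such products of degree at most $L$. If $d^n>L$ these only involve indices $i>-nm$. Then $P\circ f^n$ is a combination of products with indices $i\ge1$, whose leading forms are distinct powers of $y$. Each further iterate multiplies the degree by $d$, and the least such $n$ has $d^n\le dL$. The case of $f^{-1}$ is symmetric.
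\end{proof}

\subsubsection{The tree}
Consider the graph whose vertices are the vector spaces $\langle1,u\rangle$ and $[\psi]:=\langle1,u,u'\rangle$, for all automorphisms $\psi=(u,u')$, and whose edges are the inclusions. By the Jung--van der Kulk theorem it is a tree (see \cite{Lamy}). Automorphisms act on it by precomposition. The degree of a reduced word is the product of the degrees of its letters \cite[Theorem~2.1]{FM}. Hence
\begin{equation}\label{eq:tree}
[\psi']\text{ lies between }[\psi]\text{ and }[\psi'']\quad\Longrightarrow\quad\deg(\psi'\psi^{-1})\le\deg(\psi''\psi^{-1}).
\end{equation}
The vertices $\langle1,x_i\rangle$ and $\langle1,x_i,x_{i+1}\rangle$ form a line, the \emph{axis} of $f$, along which $f$ translates by $2m$.

\subsubsection{Branches at infinity}
Let $\hat C$ be the normalization of the projective closure of $C$, and let $E\subset\hat C$ be the set of points at infinity, so that $\#E\le D$. Let $n_0$ be the least integer with $d^{n_0}>D$. By Lemma~\ref{lem:degree}, for $n\ge n_0$ the curve $f^n(C)$ meets the line at infinity only at $I_-=[0:1:0]$, and $f^{-n}(C)$ only at $I_+=[1:0:0]$.

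Choose $\beta$ such that $\beta^{d-1}$ is the coefficient of $x^d$ in $x\circ f^{-1}$, and consider on $\hat C$ the functions
\[
X_n:=y\circ f^n,\qquad Y_n:=\beta\,x\circ f^{-n}\qquad(n\ge n_0).
\]
They have degree at most $Dd^n$. At $\xi\in E$ they have poles of orders $d^{n-n_0}m_\xi^+$ and $d^{n-n_0}m_\xi^-$, for some integers $1\le m_\xi^\pm\le\Delta^2$. By \eqref{eq:rec}, every $x_i$ with $i>n_0m$ also has a pole at each point of $E$.

Fix $\xi_0\in E$ maximizing $m^-_\xi/m^+_\xi$, and put
\[
A:=m^+_{\xi_0},\qquad B:=m^-_{\xi_0},\qquad\Phi_n:=Y_n^A/X_n^B.
\]
The function $\Phi_n$ is finite on $E$ and nonzero at $\xi_0$.

We shall use the B\"ottcher coordinates of Hubbard--Oberste-Vorth \cite{HOV}; see also \cite[Section~3]{GZ}. They are meromorphic germs $\phi^\pm$ at $I_\mp$ with $\phi^\pm\circ f^{\pm1}=(\phi^\pm)^d$, such that $\phi^+/y$ and $\phi^-/(\beta x)$ are holomorphic and equal to $1$ on the line at infinity.

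\subsection{High order contact implies reversibility}

\begin{prop}\label{prop:zero}
There is a constant $c_1$ such that one of the following holds.
\begin{enumerate}
\item The curve $C$ is special, with $r\le d^2$ and $\deg\sigma\le\Delta^{c_1}$.
\item We have $\ord_{\xi_0}(\Phi_n-\Phi_n(\xi_0))<\Delta^{c_1}$ whenever $d^{n-n_0}\ge\Delta^{c_1}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $c_1$ be a large integer; the implied constants in this proof do not depend on it. Put $k=\Delta^{c_1}$ and assume that (2) fails for some $n$. Let $t$ be a local parameter at $\xi_0$ and let
\[
\Phi_*:=(\phi^-\circ f^{-n_0})^A/(\phi^+\circ f^{n_0})^B,
\]
a unit at $\xi_0$. We have $\Phi_n\equiv\Phi_*^{d^{n-n_0}}$ modulo $t^{d^{n-n_0}}$. So $\Phi_*$ and all its powers are constant modulo $t^k$. Let $F=f\times f^{-1}$, let $\gamma_j=(f^j,f^{-j}):\hat C\to\Pbb^2\times\Pbb^2$, and let $\Gamma_j\subset\Abb^4$ be the image of $C$. Then $F(\Gamma_j)=\Gamma_{j+1}$.

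\smallskip
\emph{Step 1: a hypersurface.}
Let $j>n_0$ satisfy $2\Delta^9Dd^j<k$. Let $(\Ocal,\mathfrak m)$ be the analytic local ring at $(I_-,I_+)$, with coordinates $(x/y,1/y,y'/x',1/x')$. Along $\gamma_j$ each coordinate vanishes at $\xi_0$ to order at least $d^{j-n_0-1}\ge d^{j-2}/D$, because $x\circ f$ and $y\circ f^{-1}$ have degree less than $d$. The germ
\[
g_j:=\phi^+(x,y)^{-B}-\Phi_*(\xi_0)^{d^{j-n_0}}\phi^-(x',y')^{-A}\in\Ocal
\]
vanishes along $\gamma_j$ to order at least $k$.

Put $L=\Delta^9$ and $T=3L\Delta^2$. Weierstrass division in the variable $1/y$ gives
\[
\dim\Ocal/(g_j,\mathfrak m^T)\le BT^3<L^4/4\le h^0(\Pbb^2\times\Pbb^2,\Ocal(L,L)).
\]
Hence some nonzero section of $\Ocal(L,L)$ has its germ in $(g_j,\mathfrak m^T)$. Its pullback by $\gamma_j$ vanishes at $\xi_0$ to order at least $\min\{k,3LDd^j\}$. This exceeds $2LDd^j\ge\deg\gamma_j^*\Ocal(L,L)$, so the pullback is zero. Thus an irreducible polynomial $P_j$ of degree at most $2L$ vanishes on $\Gamma_j$.

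\smallskip
\emph{Step 2: a surface.}
Let $j'$ be the least integer with $d^{j'-1}>4L^2$. The polynomial $P_{j+j'}\circ F^{j'}$ is irreducible and vanishes on $\Gamma_j$. Its degree exceeds $2L$, by Lemma~\ref{lem:degree} applied after freezing the variables of one factor. It is therefore prime to $P_j$. So $\Gamma_j$ lies in an irreducible surface $S_j\subset\Abb^4$ of degree at most $L_1:=4L^2d^{j'}\le\Delta^{O(1)}$.

Both projections $f^{\pm j}(C)$ of $\Gamma_j$ have degree at least $d^{j-1}/D$. Suppose this exceeds $d^2L_1^2$. Then both projections of $S_j$ to $\Abb^2$ are dominant. Moreover $S_j=F^{-1}(S_{j+1})$ by B\'ezout's inequality, since these surfaces contain $\Gamma_j$ and have degrees at most $L_1$ and $d^2L_1$. All this holds for $j$ in an interval $[j_1,j_2]$ with $d^{j_1}\le\Delta^{O(1)}$ and $d^{j_2}\ge k\Delta^{-O(1)}$.

\smallskip
\emph{Step 3: a graph.}
Let $Z_j\subset\Abb^2$ be the complement of the largest open set over which the first projection of $S_j$ is finite and \'etale. Then $Z_{j+1}=f(Z_j)$. Choose linear coordinates $u_1,u_2$ on the second factor, each generating $\Cbb(S_j)$ over $\Cbb(x,y)$. The irreducible relation $R_i(x,y,u_i)=0$ has degree at most $L_1$. Let $\mathcal A$ be obtained from $\Cbb[x,y]$ by inverting the leading coefficients of $R_1,R_2$ and the discriminant of $R_1$. The algebra $\mathcal A[u_1]$ is finite \'etale over $\mathcal A$, hence normal, so it contains the integral element $u_2$. Therefore $Z_j$ lies in a curve of degree at most $4L_1^2$, for every $j\in[j_1,j_2]$.

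For $c_1$ large, Lemma~\ref{lem:degree} now shows that $Z_j$ contains no curve. Its complement is then simply connected, so the projection is an isomorphism over it, and the inverse extends across the finite set $Z_j$. The same applies to the second projection. Thus $S_j$ is the graph of an automorphism $\sigma_j$. The image of a line under $\sigma_j$ is a projection of a hyperplane section of $S_j$, so $\deg\sigma_j\le L_1$.

Since $F(S_j)=S_{j+1}$, the automorphism $\sigma:=f^j\sigma_jf^j$ is independent of $j$. It has degree at most $d^{2j_1}L_1\le\Delta^{c_1}$. It fixes $C$ pointwise because $\Gamma_j\subset S_j$.

\smallskip
\emph{Step 4: reversibility.}
Put $g=\sigma^{-1}f^{-1}\sigma$. The vertices $[\sigma g^j]=[\sigma_jf^j]$ lie on the axis of $g$. By \eqref{eq:tree}, the segment from $[f^{j_1}]$ to $[\sigma g^{j_1}]$ can contain $[f^j]$ only if $d^{|j-j_1|}\le L_1$, and likewise at $j_2$. Hence the segment from $[\sigma g^{j_1}]$ to $[\sigma g^{j_2}]$ passes, in increasing order of $j$, through all $[f^j]$ with $d^{j-j_1}>L_1$ and $d^{j_2-j}>L_1$. For $c_1$ large there are at least ten such $j$. On this common part of their axes, $f$ and $g$ translate by $2m$ in the same direction. So $\tau:=gf^{-1}$ satisfies $x_i\circ\tau=\theta_ix_i+\theta_i'$, with constants $\theta_i\ne0$ and $\theta_i'$, for $2m+4$ consecutive indices $i$.

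Compose \eqref{eq:rec} with $\tau$ and eliminate $x_{i+1}$. At interior indices this gives
\[
p_i(\theta_ix_i+\theta_i')=\theta_{i+1}p_i(x_i)+\delta_i(\theta_{i-1}-\theta_{i+1})x_{i-1}+\theta'_{i+1}+\delta_i\theta'_{i-1}.
\]
As $p_i$ is centered, $\theta_i'=0$ at these indices. For $2m$ consecutive indices we then have
\[
\theta_{i-1}=\theta_{i+1}=\theta_i^{d_i},\qquad p_i(\theta_iZ)=\theta_{i+1}p_i(Z).
\]
Extend $(\theta_i)$ to a $2$-periodic sequence. These identities then hold for all $i$, so $(\theta_ix_i)$ solves \eqref{eq:rec}, and $x_i\circ\tau=\theta_ix_i$ for all $i\in\Zbb$.

The automorphisms which multiply every $x_i$ by a constant form a group normalized by $f$. Its order is less than $d^2$, since $\theta_1=\theta_0^{d_0}$ and $\theta_0=\theta_1^{d_1}$. It contains all the $g^if^{-i}$, so $g^r=f^r$ for some $1\le r\le d^2$. This means $\sigma f^r\sigma^{-1}=f^{-r}$.

We finish as in \cite[Section~2]{GZ}. The map $\sigma^2$ commutes with $f^r$, so it fixes pointwise the infinitely many curves $f^{rj}(C)$, and $\sigma^2=\id$. Also $\sigma\ne\id$. An involution of $\Cbb^2$ is conjugate to a linear one, so $\Fix(\sigma)$ is isomorphic to $\Abb^1$ and equals $C$.
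\end{proof}

\section{Approximate proportionality of Green functions over a number field}\label{sect:green}

\subsection{Arithmetic preliminaries}
Assume now that $f$ and $C$ are defined over a number field $\Kbb\subset\Cbb$, which we enlarge when needed. Its places $v$ carry the weights $n_v=[\Kbb_v:\Qbb_v]/[\Kbb:\Qbb]$. The product formula holds with these weights, and the archimedean places have total weight $1$. Write $p_i=\sum_jp_{i,j}Z^j$ and put
\[
\ell_v:=\log\max_{i,j}\{|p_{i,j}|_v,|\delta_i|_v,|\delta_i|_v^{-1}\},\qquad h(f):=\sum_vn_v\ell_v,
\]
and $H:=\max\{1,h(f)\}$. Let $\eps_v=1$ if $v$ is archimedean and $\eps_v=-\log|N_d|_v$ otherwise. Here $N_d\ge1$ is an integer depending only on $d$, specified in the proof of Lemma~\ref{lem:split}. Thus $\sum n_v\eps_v\le c$.

\subsubsection{Green functions and canonical heights}
The Green functions $G_v^\pm=\lim d^{-n}\log^+\|f^{\pm n}\|_v$ are continuous and satisfy $G_v^\pm\circ f^{\pm1}=dG_v^\pm$. The canonical height $\widehat h_f=\sum n_v(G_v^++G_v^-)$ vanishes at periodic points; see \cite{BS,Kaw}. We drop the index $v$ when the place is fixed.

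If $|y|\ge\max\{1,|x|\}$, then $|y\circ f_i-y^{d_i}|\le e^{c(\ell_v+\eps_v)}|y|^{d_i-1}$, and there is a similar bound for $f_i^{-1}$. The usual telescoping argument therefore gives
\begin{equation}\label{eq:green}
\bigl|\max\{G^+,G^-\}-\log^+\|\cdot\|\bigr|\le c(\ell_v+\eps_v),
\end{equation}
together with the following facts, for any $M\ge c(\ell_v+\eps_v)$. The map $f$ sends the set
\[
V^+(M):=\{|x|\le\max\{|y|,e^M\}\}
\]
into itself. At the points of this set where $|y|>e^M$, the difference $|G^+-\log|y||$ is zero if $v$ is finite, and at most $e^M/|y|$ if $v$ is archimedean. The symmetric statements hold for $f^{-1}$, $V^-(M)$ and $G^--\log|\beta x|$. Note that $|\log|\beta|_v|\le c\ell_v$.

We view $G_v^\pm$ as subharmonic functions on $C_v$, the analytification of $\hat C\setminus E$ over $\Cbb_v$. At finite places this is a Berkovich curve, and we use Thuillier's potential theory~\cite{Thu}. We normalize by $\ddc\log|z|=\delta_0$. Then $\ddc G^\pm$ has mass at most $D$ and is supported in $\{G^\pm=0\}$.

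\subsubsection{The height of the curve}
The next lemma is an elementary quantitative form of Zhang's inequality; see \cite{MY} for general results of this type. We write $h(R)$ for the projective height of the coefficients of a polynomial $R$.

\begin{lem}\label{lem:height}
Let $R\in\overline\Qbb[X,Y]$ be irreducible of degree $L$. If $R$ vanishes at more than $2L^2$ points of Weil height at most $H'$, with $H'\ge1$, then $h(R)=O(LH')$.
\end{lem}
\begin{proof}
By B\'ezout's theorem, the space $V$ of polynomials of degree at most $2L$ vanishing at these points consists of the products $RS$ with $\deg S\le L$. Its codimension is at most $3\dim V$. Let $h(V)$ be the height of its Pl\"ucker vector, with Euclidean norms at infinity. It equals the height of the annihilator of $V$ \cite[\S2.8]{BG}, which has a basis of evaluation forms. Hadamard's inequality gives
\[
h(V)\le3\dim V\,\bigl(2LH'+\log(2L+1)\bigr).
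\]
On the other hand $\|RS\|_v=\|R\|_v\|S\|_v$ at finite places, and $\|RS\|_v\ge e^{-O(L)}\|R\|_v\|S\|_v$ at the others, by the lemmas of Gauss and Gelfond \cite[\S1.6]{BG}. Taking the top exterior power of $S\mapsto RS$, we get $h(V)\ge\dim V\,(h(R)-O(L))$.
\end{proof}

\begin{lem}\label{lem:M}
Assume that
\begin{equation}\label{eq:hyp}
C\text{ contains more than }2\Delta^4\text{ algebraic points with }\widehat h_f\le H.
\end{equation}
Then there are numbers $M_v\ge\ell_v+\eps_v$, almost all zero, with $\sum n_vM_v\le\Delta^{O(1)}H$, such that for all $n\ge n_0$
\[
\bigl|d^nG^+-\log^+|X_n|\bigr|\le M_v\quad\text{on }C_v.
\]
Where $|X_n|>e^{M_v}$, the left-hand side is zero if $v$ is finite, and at most $e^{M_v}/|X_n|$ if $v$ is archimedean. The same holds for $G^-$ and $Y_n$.
\end{lem}
\begin{proof}
The curve $f^{n_0}(C)$ has an equation $R^+$ with leading form $x^L$, where $L\le\Delta^2$. By \eqref{eq:green} and Lemma~\ref{lem:height}, $h(R^+)\le\Delta^{O(1)}H$. At a point of this curve with $|x|>\max\{1,|y|\}$, the equation gives $|x|\le\Delta^{4\eps_v}\|R^+\|_v$. Define $R^-$ in the same way for $f^{-n_0}(C)$, and put
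\[
M_v':=c(\ell_v+\eps_v)+4\eps_v\log\Delta+\log\|R^+\|_v+\log\|R^-\|_v.
\]
Then $f^{\pm n}(C)\subset V^\pm(M_v')$ for $n\ge n_0$, and $M_v:=4M_v'$ has the required properties.
\end{proof}

\subsection{Approximate proportionality}
Let $\kappa_v\ge0$ be the least number such that
\[
AG_v^--BG_v^+\le\kappa_v\quad\text{and}\quad G_v^+-\Delta^2G_v^-\le\kappa_v\quad\text{on }C_v,
\]
and put $\kappa:=\sum n_v\kappa_v$. In particular
\begin{equation}\label{eq:compare}
G_v^\pm\le\Delta^2G_v^\mp+\kappa_v\quad\text{on }C_v.
\end{equation}
The proof below shows, under \eqref{eq:hyp}, that the $\kappa_v$ are finite and almost all zero.

\begin{prop}\label{prop:upper}
There is a constant $c_2\ge5$ with the following property. Let $0<\eta\le1$ and $N=(\Delta/\eta)^{c_2}$. If $C$ contains more than $N$ algebraic points with $\widehat h_f\le H/N$, then $\kappa\le\eta H$.
\end{prop}
\begin{proof}
Hypothesis \eqref{eq:hyp} holds. Put $\Ecal_v:=\int_{C_v}G^-\ddc G^+$ and let $n\ge n_0$. We first show that
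\begin{equation}\label{eq:energy}
\sum n_v\Ecal_v\le\Delta^{O(1)}d^{-n}H\qquad\text{if }N\ge2(Dd^n)^3.
\end{equation}
The map $X_n:\hat C\setminus E\to\Abb^1$ is finite. The characteristic polynomial $\prod_{X_n(z)=X}(Y-Y_n(z))$ is a power $R^k$ of an irreducible polynomial $R(X,Y)$, with $k\deg R\le Dd^n$. Our small points give more than $2(Dd^n)^2$ zeros of $R$, which have height at most $cH$ by \eqref{eq:green}. So $h(R)\le cH\deg R$ by Lemma~\ref{lem:height}. The integral $\int\log^+|Y_n|\ddc\log^+|X_n|$ is the logarithm of the Mahler measure of $R^k$, or of its Gauss norm if $v$ is finite. With $g^+=d^{-n}\log^+|X_n|$ and $g^-=d^{-n}\log^+|Y_n|$, we obtain
\[
\sum n_v\int_{C_v}g^-\ddc g^+\le cDd^{-n}H.
\]
The function $G^+-g^+$ is harmonic near $E$ and vanishes on $E$. Green's formula and Lemma~\ref{lem:M} give
\[
\Ecal_v-\int g^-\ddc g^+=\int(G^--g^-)\ddc G^++\int(G^+-g^+)\ddc g^-\le\frac{2DM_v}{d^n},
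\]
and \eqref{eq:energy} follows.

Next we pass from the integral to a supremum. By the choice of $\xi_0$, the function $u:=\max\{AG^--BG^+,0\}$ extends continuously to $E$, and it is subharmonic on $\{G^+>0\}\cup E$. Put $g:=\max\{\log|X_n|-M_v,0\}$. The function $d^nG^+-g$ is nonnegative, extends continuously to $E$, and vanishes on $\{G^+=0\}$. Hence
\[
Ad^n\Ecal_v-\int u\ddc g=\int u\ddc(d^nG^+-g)=\int(d^nG^+-g)\ddc u\ge0,
\]
the last integral being taken over $C_v\cup E$.

If $v$ is finite, $\ddc g$ gives mass at least $1$ to each boundary point of $\{g>0\}$. So $u\le Ad^n\Ecal_v$ on this set, by the maximum principle. If $v$ is archimedean, the function $w\mapsto\sum_{X_n(z)=w}u(z)$ is nonnegative and subharmonic on the disk $\{e^{M_v}<|w|\le\infty\}$, with boundary mean $\int u\ddc g$. By Poisson's inequality it is at most three times this mean for $|w|\ge2e^{M_v}$. In both cases
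\[
u\le3Ad^n\Ecal_v\quad\text{on }\{\log|X_n|>2M_v\}.
\]
On the boundary of this set $G^+\le3M_vd^{-n}$. The maximum principle for $G^-$ on the compact complement then gives
\[
\sup u\le3Ad^n\Ecal_v+3BM_vd^{-n}.
\]
Exchanging the two time directions, and using a point of $E$ which maximizes $m^+_\xi/m^-_\xi$, we bound $\sup(G^+-\Delta^2G^-)$ in the same way. Sum over $v$ and apply \eqref{eq:energy} with $2n$ in place of $n$. This gives $\kappa\le\Delta^{O(1)}d^{-n}H$ as soon as $N\ge2(Dd^{2n})^3$. It remains to take $d^n$ of size $\Delta^{O(1)}/\eta$.
\end{proof}

\section{A lower bound from the archimedean places}\label{sect:arch}

In this section and in \S\S\ref{sect:rescale}--\ref{sect:gain}, we assume \eqref{eq:hyp} and alternative (2) of Proposition~\ref{prop:zero}.

\subsection{The auxiliary function}\label{sect:aux}
Let $n$ satisfy $d^{n-n_0}\ge\Delta^{c_1}$, and write $X=X_n$, $\Phi=\Phi_n$. The function $\Phi$ is not constant, and all its poles are zeros of $X$. For $\gamma$ in the finite set $\Sigma:=\Phi(E)$ put
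\[
\nu_\gamma:=\max_{\xi\in E,\ \Phi(\xi)=\gamma}\frac{\ord_\xi(1/X)}{\ord_\xi(\Phi-\gamma)},\qquad\nu:=\sum_{\gamma\in\Sigma}\nu_\gamma,
\]
and let $\zeta_\gamma\in E$ attain the maximum. For $\gamma_0:=\Phi(\xi_0)\ne0$ the zero estimate gives
\begin{equation}\label{eq:nu}
d^n\Delta^{-c_1-1}\le\nu_{\gamma_0}\le\nu\le Dd^n.
\end{equation}
Put $t_v:=\Delta^3M_v$ and $\Omega_v:=\{\log|X|>t_v\}$, an open neighborhood of $E$ in $C_v\cup E$. Put $\rho_v:=d^n\kappa_v$ if $v$ is finite and $\rho_v:=d^n\kappa_v+e^{-\Delta/2}$ otherwise.

\begin{lem}\label{lem:Phi}
On the closure of $\Omega_v$ we have $\log|\Phi|\le\rho_v$. The inequality is strict if $v$ is archimedean.
\end{lem}
\begin{proof}
At a point of $\Omega_v\setminus E$ where $|\Phi|>1$, both $\log|X_n|$ and $\log|Y_n|$ exceed $\Delta M_v$. By Lemma~\ref{lem:M}, $\log|\Phi|$ equals $d^n(AG^--BG^+)$ there, up to an archimedean error of at most $2\Delta^2e^{1-\Delta}<e^{-\Delta/2}$.
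\end{proof}

\subsection{The product formula}

\begin{prop}\label{prop:arch}
We have $\kappa H\ge\Delta^{-O(1)}$.
\end{prop}
\begin{proof}
Consider $W_v:=\log|X|_v+\sum_\gamma\nu_\gamma\log|\Phi-\gamma|_v$. A positive integer multiple of it is $\log|\cdot|_v$ of a rational function which does not depend on $v$. This function has no pole outside $\{X=0\}$ and does not vanish at the points $\zeta_\gamma$. So $\sum_vn_vW_v(\zeta_\gamma)=0$ for each $\gamma\in\Sigma$.

If $v$ is finite, Lemma~\ref{lem:Phi} and the maximum principle give $W_v\le t_v+\nu\rho_v$ on $\Omega_v$. If $v$ is archimedean, put $Z=e^{-\rho_v}\Phi$ and $z_\gamma=e^{-\rho_v}\gamma$. These have modulus less than $1$ on $\overline{\Omega_v}$, so $|Z-z_\gamma|\le|1-\bar z_\gamma Z|$ there. The maximum principle gives
\[
W_v-\sum_\gamma\nu_\gamma\log|1-\bar z_\gamma Z|\le t_v+\nu\rho_v\quad\text{on }\Omega_v.
\]
Evaluate at the points $\zeta_\gamma$, and sum with the weights $\nu_\gamma n_v$. With $t=\sum n_vt_v$ and $\rho=\sum n_v\rho_v$, we get
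\begin{equation}\label{eq:I}
\sum_{v|\infty}n_vI_v\le\nu t+\nu^2\rho,
\end{equation}
where
\[
I_v:=-\sum_{\gamma,\gamma'}\nu_\gamma\nu_{\gamma'}\log|1-z_\gamma\bar z_{\gamma'}|=\sum_{j\ge1}\frac1j\Bigl|\sum_\gamma\nu_\gamma z_\gamma^j\Bigr|^2\ge0.
\]

We bound these power sums from below by the classical positive kernel argument. Put $\tau=(\nu_{\gamma_0}/2\nu)^2$, so that $\Delta^{-O(1)}\le\tau\le1/4$ by \eqref{eq:nu}. We have $1/j\ge\tau(1-\tau)^j$, and $\operatorname{Re}\frac z{1-z}\ge-\frac12$ on the unit disk. If $|z_{\gamma_0}|^2\ge1-\tau$, isolating the term $\gamma=\gamma'=\gamma_0$ gives
\[
I_v\ge\tau\sum_{\gamma,\gamma'}\nu_\gamma\nu_{\gamma'}\operatorname{Re}\frac{(1-\tau)z_\gamma\bar z_{\gamma'}}{1-(1-\tau)z_\gamma\bar z_{\gamma'}}\ge\tau\Bigl(\frac{\nu_{\gamma_0}^2}{4\tau}-\frac{\nu^2}2\Bigr)=\frac{\tau\nu^2}2.
\]

By \eqref{eq:nu} we can choose $n$, with $d^n\le\Delta^{O(1)}H$, such that $t/\nu<\tau/4$. Suppose that $\rho\le\tau/8$. The numbers $\rho_v-\log|\gamma_0|_v$ are nonnegative, and their weighted sum is $\rho$ by the product formula. So they are at most $\tau/2$ on a set of archimedean places of weight at least $3/4$. At these places $|z_{\gamma_0}|^2\ge1-\tau$. Then \eqref{eq:I} gives $3\tau/8\le t/\nu+\rho<3\tau/8$, which is absurd. Hence $d^n\kappa+e^{-\Delta/2}=\rho>\tau/8$. As $\Delta$ is large, $d^n\kappa\ge\tau/16$.
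\end{proof}

\section{A lower bound from the places of bad reduction}\label{sect:bad}

The main results will follow from Propositions~\ref{prop:upper} and~\ref{prop:arch} together with the next estimate, in which the assumptions are those of Section~\ref{sect:arch}.

\begin{prop}\label{prop:bad}
We have $H\le\Delta^{O(d\log d)}(\kappa+1)$.
\end{prop}

Fix $c_3$ with $\sum n_vM_v\le\Delta^{c_3}H/4$. Call a place $v$ \emph{degenerate} if
\[
\ell_v>0,\qquad M_v\le\Delta^{c_3}\ell_v,\qquad\kappa_v+\eps_v\le\Delta^{-c_4}\ell_v.
\]
The constant $c_4$ is taken large enough for Lemmas~\ref{lem:both}--\ref{lem:cluster}. The implied constants in these lemmas do not depend on it. In \S\S\ref{sect:rescale}--\ref{sect:split} we fix a degenerate place $v$. We put $\varpi=4$ if $v$ is archimedean and $\varpi=1$ otherwise.

\subsection{Rescaling}\label{sect:rescale}
The system
\[
r_i=\max\Bigl\{\max_{j<d_i}\frac{\log|p_{i,j}|}{d_i-j},\ \frac{r_{i+1}}{d_i},\ \frac{r_{i-1}+\log|\delta_i|}{d_i}\Bigr\}
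\]
has a unique $m$-periodic solution, because the right-hand side is a contraction. Looking at the least and the largest $r_i$, we see that $0\le r_i\le\ell_v$. The $r_i$ solve an invertible rational linear system with constant terms in $\log|\Cbb_v^\times|$. So $r_i=\log|\mu_i|$ for an $m$-periodic sequence $\mu_i\in\Cbb_v^\times$. The functions $z_i:=x_i/\mu_i$ satisfy
\begin{equation}\label{eq:rec2}
P_i(z_i)=a_iz_{i+1}+b_iz_{i-1},
\end{equation}
where $P_i$ is monic and centered. For each $i$, the largest absolute value among $a_i$, $b_i$ and the nonleading coefficients of $P_i$ is exactly $1$.

Put $\ell^+=\max_i\log|a_i|^{-1}$ and $\ell^-=\max_i\log|b_i|^{-1}$. From $\log|a_i|=r_{i+1}-d_ir_i$ we get $\max r_i\le\ell^+$. Since $\log|b_i|=\log|\delta_i|+r_{i-1}-d_ir_i$, it follows that
\begin{equation}\label{eq:ell}
\ell_v\le(d+1)\max\{\ell^+,\ell^-\}.
\end{equation}

Put $u_i:=\log^+(|z_i|/\varpi)$. Where $u_i>0$, relation \eqref{eq:rec2} gives
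\begin{equation}\label{eq:convex}
d_iu_i\le\log\frac{\max\{|a_iz_{i+1}|,|b_iz_{i-1}|\}}{\varpi}\le\max\{u_{i+1},u_{i-1}\}.
\end{equation}
If $u_{i+1}\ge d_iu_i>0$, then by induction $u_{j+1}\ge d_ju_j$ for all $j\ge i$, and so $u_i\le w_i^+G^+$. Likewise $u_{i-1}\ge d_iu_i>0$ implies $u_i\le w_i^-G^-$. In all cases
\begin{equation}\label{eq:uG}
u_i\le\max\{w_i^+G^+,w_i^-G^-\}.
\end{equation}

We first show that $f$ degenerates in both time directions. This plays the role of the equality $|\Jac(f)|=1$ in \cite{DF}.

\begin{lem}\label{lem:both}
We have $\min\{\ell^+,\ell^-\}\ge\Delta^{-O(1)}\ell_v$.
\end{lem}
\begin{proof}
The argument is symmetric under $i\mapsto1-i$, so by \eqref{eq:ell} we may assume $\ell^+\ge\ell_v/(d+1)$. Choose $l\ge1$ with $|a_l|=e^{-\ell^+}$ and $2D\le w^+_{l+1}<2dD$. Let $n\ge n_0$ and $i=-nm$. The function $z_i$ is proportional to $Y_n$, so it is a finite map $C_v\to\Abb^1$ of some degree $N\le Dd^n$. Put $L:=d_{i+1}\cdots d_l=d^nw_{l+1}^+$, so that $L\ge2N$.

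We work on the subset $\{u_i\le\ell_v\}$ of $C_v$. There $G^-\le cM_vd^{-n}$ by Lemma~\ref{lem:M}. By \eqref{eq:compare} and \eqref{eq:uG},
\[
u_{l+1}\le2dD\,(c\Delta^2M_vd^{-n}+\kappa_v)\le\ell^+,
\]
for $c_4$ large and a suitable $n$ with $d^n\le\Delta^{O(1)}$. Thus $|a_lz_{l+1}|\le\varpi$. Put $\theta:=\ell^-+c\eps_v$. Descending induction from $j=l$, using \eqref{eq:convex} and \eqref{eq:rec2}, gives $d_ju_j\le u_{j-1}\le d_ju_j+\theta$ for all $j\le l$. Therefore
\[
0\le u_i/L-u_l\le\theta.
\]

Suppose that $\theta<\ell_v/2L$. Then $u_l>0$ over the annulus $\ell_v/2\le u_i\le\ell_v$. The norm of $z_l$ under the map $z_i$ is thus a polynomial with no zero in this annulus. The mean of the logarithm of its modulus on circles is then an affine function of $u_i$, with an integer slope $k$. It differs from $N(u_i/L+\log\varpi)$ by an amount in $[-N\theta,0]$. Hence $|k-N/L|\le2N\theta/\ell_v<N/L$. This is impossible, since $0<N/L\le1/2$. So $\ell^-\ge\ell_v/2L-c\eps_v\ge\ell_v/4L$.
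\end{proof}

\subsection{Splitting the curve}\label{sect:split}

\begin{lem}\label{lem:split}
There exist indices $k\le l<k+m$, a polynomial $Q$ of degree $d_k\cdots d_l$, a number $\Theta\ge\Delta^{-O(1)}\ell_v$, and at least two disjoint disks $\{|Z-\alpha_j|\le r\}$, centered at roots of $Q$ and containing all of them, with the following properties. Put $R=\varpi e^\Theta$. The disks lie in $\{|Z|<R\}$. At every point where $|z_{k-1}|\le R$, $|z_k|\le R$ and $\min_j|z_k-\alpha_j|\ge r$, we have
\begin{equation}\label{eq:rouche}
\varpi\max\bigl\{|a_lz_{l+1}-Q(z_k)|,\ |a_l|R\bigr\}<|Q(z_k)|.
\end{equation}
\end{lem}
\begin{proof}
Let $K$ be a large constant depending only on $d$. In this proof the constants $c$ do not depend on $K$. Put $\ell^*=\min\{\ell^+,\ell^-\}$. By the pigeonhole principle there is $\theta\in[\ell^*K^{-2m-1},\ell^*K^{-1}]$ such that each of the $|a_i|,|b_i|$ is either at least $e^{-\theta}$ or at most $e^{-K\theta}$. In the second case we call the coefficient \emph{small}. By Lemma~\ref{lem:both}, $\theta\ge\Delta^{-O(1)}\ell_v$, and $\theta\ge\eps_v$ for $c_4$ large.

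Some $a_i$ and some $b_i$ are small. Choose $k\le l$ with $b_k$ and $a_l$ small and $l-k$ minimal. Then $l-k<m$, and none of $a_k,\ldots,a_{l-1},b_{k+1},\ldots,b_l$ is small. Define polynomials by $q_{k-1}=0$, $q_k=Z$ and
\[
a_jq_{j+1}=P_j(q_j)-b_jq_{j-1}\quad(k\le j<l),\qquad Q:=P_l(q_l)-b_lq_{l-1}.
\]
The leading coefficient of $Q$ has modulus at least $1$. Its coefficients, and hence its roots, are bounded by $e^{c\theta}$.

We claim that two roots of $Q$ are at distance at least $e^{-c\theta}$. If $l=k$, then $Q=P_k$ has a nonleading coefficient of modulus $1$, and its roots sum to zero. The claim follows provided $d!$ divides $N_d$.

Let $l>k$. We check first that $Q$ has two distinct roots for all complex values of the parameters with $a_k\cdots a_{l-1}b_{k+1}\cdots b_l\ne0$. Otherwise $Q=\tilde q^{\,d_l}$, where $\tilde q$ has the same leading term as $q_l$. Since $P_l$ is centered, $\deg(\tilde q^{\,d_l}-q_l^{d_l})<(d_l-1)\deg q_l$, which forces $\tilde q=q_l$. Then $b_lq_{l-1}$ is a polynomial in $q_l$, contradicting $0<\deg q_{l-1}<\deg q_l$.

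Now consider $\prod(Z-\alpha+\alpha')$, the product being over all pairs of roots of $Q$. By the Nullstellensatz, its nonleading coefficients generate the unit ideal in the $\Qbb$-algebra generated by the coefficients of $P_k,\ldots,P_l$ and by $a_k^{\pm1},\ldots,a_{l-1}^{\pm1},b_{k+1}^{\pm1},\ldots,b_l^{\pm1}$, all viewed as indeterminates. Fix an identity expressing this for each of the finitely many sequences $(d_k,\ldots,d_l)$ with product at most $d$. Let $N_d$ be $d!$ times a common denominator of these identities. Evaluating at $v$, we see that one of the nonleading coefficients has modulus at least $e^{-c\theta}$. The claim follows.

There are fewer than $d^2$ distances between roots. By the pigeonhole principle again, there is $r\in[e^{-c\theta},1]$ such that each distance is less than $r/\varpi$ or greater than $\varpi r$, and the second case occurs. Choose one root $\alpha_j$ in each of the resulting clusters. The disks of radius $r$ about the $\alpha_j$ are disjoint, and
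\[
|Q(Z)|\ge(r/\varpi)^d\ge e^{-c\theta}\quad\text{if }\min_j|Z-\alpha_j|\ge r.
\]
Take $\Theta=c\theta$ so large that the disks lie in $\{|Z|<R\}$. By \eqref{eq:rec2}, the difference $a_lz_{l+1}-Q(z_k)$ is a polynomial in $b_kz_{k-1}$ and $z_k$ which is divisible by $b_kz_{k-1}$. It has degree at most $d$ and coefficients bounded by $e^{c\theta}$. So the left-hand side of \eqref{eq:rouche} is at most $e^{(c-K)\theta}$, and it suffices to take $K$ large.
\end{proof}

We shall use Rouch\'e's theorem on compact domains of $C_v$. It also holds at finite places. Indeed, if $|g-g'|<|g'|$ on the boundary, then $\log|g/g'|$ vanishes near the boundary, and the Poincar\'e--Lelong formula shows that $g$ and $g'$ have equally many zeros.

\begin{lem}\label{lem:cluster}
There is a constant $c_5$ with the following property. Let $j\ge1$ and $d^{n-j}\ge\Delta^{c_5}$, and put $t_v^*:=d^{n-j}\Delta^{-c_5}\ell_v$. Then $X_n$ has degree at most $(1-1/d)^jDd^n$ on each connected component of $\{\log|X_n|\le3t_v^*\}\subset C_v$.
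\end{lem}
\begin{proof}
Suppose that $u_{i-1}>\frac12\max\{\Theta,u_i\}$ at some point of $C_v$, with $i\ge1$. By \eqref{eq:convex} we have $u_{i-2}\ge d_{i-1}u_{i-1}$, and so $u_{i-1}\le w^-_{i-1}G^-\le G^-$. By \eqref{eq:green} and at most $m$ steps of \eqref{eq:rec}, we have $w_i^+G^+\le c(\max\{u_{i-1},u_i\}+M_v)$. With \eqref{eq:compare} this gives
\[
u_{i-1}\le c\Delta^2(2u_{i-1}+M_v)/w_i^++\kappa_v.
\]
Since $\kappa_v\le\Theta/4$ and $M_v\le\Delta^{O(1)}\Theta$, we deduce $w_i^+\le\Delta^{O(1)}$. Hence there is $i_1>n_0m$, with $i_1\equiv k\pmod m$ and $w^+_{i_1}\le\Delta^{O(1)}$, such that
\begin{equation}\label{eq:dom}
u_{i-1}\le\tfrac12\max\{\Theta,u_i\}\quad\text{on }C_v,\text{ for all }i\ge i_1.
\end{equation}

For $i\ge i_1$ put $U_i:=\{u_i\le\Theta\}=\{|z_i|\le R\}$, a compact subset of $C_v$. Outside $U_i$ we have $u_{i+1}\ge d_iu_i$, by \eqref{eq:convex} and \eqref{eq:dom}. So $U_{i+1}\subset U_i$. Define the \emph{mass} of a union $W$ of components of $U_i$ as the number of zeros of $z_i$ in $W$, divided by $w_i^+$. The total mass is at most $D$. Where $|z_i|=R$ we have $|z_{i-1}|\le R$, hence $|a_iz_{i+1}-z_i^{d_i}|<R^{d_i}$. By Rouch\'e's theorem, $W$ and $W\cap U_{i+1}$ have the same mass.

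Now let $i\equiv k\pmod m$, let $W$ be a component of $U_i$, and put $i'=i+l-k+1\le i+m$. By periodicity, \eqref{eq:rouche} applies to $z_{i-1},z_i,z_{i'}$. It shows that $W\cap U_{i'}$ is covered by the disjoint compact sets $W_\alpha:=W\cap\{|z_i-\alpha|\le r\}$, where $\alpha$ runs over the centers of the disks. It also shows that $z_{i'}$ and $Q(z_i)$ have equally many zeros in $W_\alpha$. Each disk misses a root of $Q$, and $\deg Q=w^+_{i'}/w^+_i\le d$. So the mass of $W_\alpha\cap U_{i'}$ is at most $1-1/d$ times that of $W$.

By induction, every component of $U_{i_1+jm}$ has mass at most $(1-1/d)^jD$. For $c_5$ large we have $nm+1\ge i_1+jm$, so such a component contains at most $(1-1/d)^jDd^n$ zeros of $X_n=\mu_1z_{nm+1}$. Finally, outside $U_{i_1+jm}$ we have
\[
\log|X_n|\ge u_{nm+1}>\Theta d^{n-j}/w_{i_1}^+\ge3t_v^*.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bad}}\label{sect:gain}
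We may assume $H=h(f)$. With the notation of \S\ref{sect:aux}, put
\[
\Psi:=\prod_{\gamma\in\Sigma}(\Phi-\gamma),\qquad\lambda:=1/\max_\gamma\nu_\gamma,\qquad W_v:=\log|\Psi|_v+\lambda\log|X|_v.
\]
By \eqref{eq:nu}, $(Dd^n)^{-1}\le\lambda\le\Delta^{c_1+1}d^{-n}$. As before, a positive multiple of $W_v$ is $\log|\cdot|_v$ of a fixed rational function, which has no pole outside $\{X=0\}$ and is nonzero at some $\zeta\in E$. Thus $\sum n_vW_v(\zeta)=0$. At every place, Lemma~\ref{lem:Phi} and the maximum principle give
\begin{equation}\label{eq:trivial}
W_v\le\lambda t_v+D(\rho_v+\eps_v)\quad\text{on }\Omega_v.
\end{equation}

Let $j$ be the least integer with $(1-1/d)^jD\Delta^{c_1+1}\le1/2$. Then $j=O(d\log\Delta)$, and $s:=(1-1/d)^jDd^n$ satisfies $1/s\ge2\lambda$. Put $\Lambda:=Dd^j\Delta^{c_5}\le\Delta^{O(d\log d)}$; it does not depend on $n$. Choose $n$, with $d^n\le\Delta^{O(d\log d)}$, so large that \S\ref{sect:aux} and Lemma~\ref{lem:cluster} apply, that $t_v^*>t_v$ at all degenerate places, and that
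\[
\lambda\sum n_vt_v\le H/4\Lambda.
\]

We improve \eqref{eq:trivial} at a degenerate place $v$. Write $t=t_v^*$, and let $\varphi(t')$ be the maximum of $\log|\Psi|$ on $\{\log|X|=t'\}$. We claim that
\begin{equation}\label{eq:three}
\varphi(2t)\le\max\{\varphi(3t),\ \varphi(t)-t/s\}+\eps_v\log(8s).
\end{equation}
Fix a component of $\{\log|X|\le3t\}$. On it $X$ has degree at most $s$, by Lemma~\ref{lem:cluster}. The elementary symmetric functions of the values of $\Psi$ on the fibers of $X$ in this component are Laurent series $S_k=\sum_iS_{k,i}X^i$, with $1\le k\le s$, which converge for $0<|X|\le e^{3t}$. If $v$ is archimedean, Cauchy's inequalities give
\[
|S_{k,i}|e^{2it}\le
\begin{cases}(se^{\varphi(3t)})^ke^{-it}&\text{if }i\ge0,\\ (se^{\varphi(t)})^ke^{-|i|t}&\text{if }i\le-1.\end{cases}
\]
Let $\psi$ be the maximum in \eqref{eq:three}. Since $t\ge1$ and $k\le s$, we get $|S_k|\le4(se^\psi)^k$ on $\{|X|=e^{2t}\}$. Hence $|\Psi|\le2\max_k|S_k|^{1/k}\le8se^\psi$ there. If $v$ is finite, the same argument applies without the factors $s$, $4$ and $2$. This proves \eqref{eq:three}.

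By the maximum principle, $\omega(t'):=\varphi(t')+\lambda t'$ is the maximum of $W_v$ on $\{\log|X|\ge t'\}$, so it is nonincreasing. As $1/s\ge2\lambda$, \eqref{eq:three} gives
\[
W_v(\zeta)\le\omega(2t)\le\omega(t)-\lambda t+\eps_v\log(8s).
\]
Here $\omega(t)$ is bounded by \eqref{eq:trivial}, and $\lambda t\ge\ell_v/\Lambda$. Summing over all places, we obtain
\[
\frac1\Lambda\sum_{v\text{ degenerate}}n_v\ell_v\le\frac H{4\Lambda}+D(d^n\kappa+c)+c\log(8Dd^n).
\]
A place which is not degenerate satisfies $\ell_v\le\Delta^{-c_3}M_v+\Delta^{c_4}(\kappa_v+\eps_v)$. So the sum on the left is at least $3H/4-\Delta^{c_4}(\kappa+c)$. The proposition follows.\qed

\subsection{Proofs of the main results}
We begin with the Bogomolov-type statement.

\begin{thm}\label{thm:nbfield}
Let $f$ be a normalized H\'enon map of degree $d$ and let $C$ be an irreducible curve of degree $D$, both defined over $\overline\Qbb$. Suppose that $C$ is not special. Then
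\[
\#\Bigl\{p\in C(\overline\Qbb):\ \widehat h_f(p)\le\frac{\max\{1,h(f)\}}N\Bigr\}\le N,
\]
both for $N=c(d)D^{c_*d\log d}$ and for $N=c(d)(D\max\{1,h(f)\})^{c_*}$. Here $c_*$ is absolute and $c(d)$ depends only on $d$. The same holds if one only assumes that alternative (1) of Proposition~\ref{prop:zero} fails.
\end{thm}
\begin{proof}
Alternative (2) holds, and we may assume \eqref{eq:hyp}. Proposition~\ref{prop:arch} gives $\kappa/H\ge\Delta^{-O(1)}H^{-2}$. We also have $\kappa/H\ge\Delta^{-O(d\log d)}$. Indeed, this is Proposition~\ref{prop:bad} if $\kappa\ge1$. If $\kappa<1$, that proposition gives $H\le\Delta^{O(d\log d)}$, and we use the first bound. Now apply Proposition~\ref{prop:upper}, with $\eta$ equal to half of either lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $f=\psi^{-1}g\psi$ with $g$ normalized, so that $\deg g\le\deg f$. The segment from $[\id]$ to $[f]$ contains an edge of the axis of $f$. It therefore contains a vertex $[(x_i,x_{i+1})\circ\psi]$, where the $x_i$ are attached to $g$. Replacing $\psi$ by $(x_i,x_{i+1})\circ\psi$ permutes the factors of $g$ cyclically, and then $\deg\psi\le\deg f$ by \eqref{eq:tree}. The curve $\psi(C)$ has degree at most $dD$. So we may assume that $f$ is normalized of degree $d$.

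Take finitely many distinct periodic points on $C$. Let $S$ be the spectrum of a finitely generated $\overline\Qbb$-subalgebra of $\Cbb$ over which $f^{\pm1}$, $C$ and these points are defined. Consider the following condition on $s\in S$: some polynomial involution of degree at most $\Delta^{c_1}$ fixes $C_s$ pointwise and conjugates $f_s^r$ to $f_s^{-r}$, for some $1\le r\le d^2$. It is constructible by Chevalley's theorem. It fails at the generic point, because the fixed locus of such an involution is irreducible and $C$ is not special.

After shrinking $S$, the condition fails for every $s\in S(\overline\Qbb)$, the curve $C_s$ is irreducible of degree $D$, and the chosen points remain distinct and periodic. The first bound of Theorem~\ref{thm:nbfield}, applied to $(f_s,C_s)$, gives the first assertion.

For the second, let $S_0$ be the smallest $\overline\Qbb$-subvariety containing $f$ in the space of normalized maps with the given $d_i$. It depends only on $f$, and $S\to S_0$ is dominant. There is $h_0$ such that the algebraic points of $S_0$ of height at most $h_0$ are Zariski dense: take the preimages, under a Noether normalization, of the points whose coordinates are roots of unity. We can thus choose $s$ with $h(f_s)\le h_0$, and apply the second bound of Theorem~\ref{thm:nbfield}.
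\end{proof}

\end{document}
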